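\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Ot}{\widetilde{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Optimal Complexity of a Subgradient Method with Random Reflections for Nonsmooth Constrained Log-Concave Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a standard Gaussian restricted to a convex set in $\Rb^d$ containing the unit ball can be sampled with $\Ot(d)$ separation queries, and a density proportional to $e^{-f(x)-|x|^2/2}$, with $f$ convex and $G$-Lipschitz, with $\Ot(G+\sqrt d)$ subgradient queries. The earlier bounds were $\Ot(d^2)$, from a warm start, and $\Ot(G^2)$. Our bounds need no warm start and are polylogarithmic in the accuracy. Up to logarithms, the first is optimal, and so is the second when $G\le d\le G^2$. The proofs rest on a formula for second differences of the Wasserstein distance along a random path.\\
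\emph{Keywords:} Log-Concave Sampling, Nonsmooth Potentials, Convex Bodies, Oracle Complexity, Optimal Transport
\end{abstract}

\section{Introduction}

This paper is about drawing a random point from a density
\begin{equation}\label{target}
\mu(x)\;\propto\; e^{-f(x)}\,\mathbf 1_K(x),
\end{equation}
where $K\subset\Rb^d$ is a closed convex set and $f$ is a convex function with no smoothness. We have a separation oracle for $K$, and an oracle that returns the value and one subgradient of $f$. The law of the output must be within total variation distance $\varepsilon$ of $\mu$. The cost is the expected number of queries; arithmetic is exact and free. The symbol $\Ot$ hides powers of the logarithms of $1/\varepsilon$ and of the problem parameters.

Polynomial algorithms for \eqref{target} go back to Dyer, Frieze, and Kannan \cite{DFK}. For the standard Gaussian restricted to a set containing the unit ball, Cousins and Vempala \cite{CV} obtained $\Ot(d^3)$ queries for the first sample and $\Ot(d^2)$ for each further one. For the uniform law on an isotropic body, the cost is $\Ot(d^2)$ from a warm start \cite{KLS97,KVZ}, and higher from a cold start \cite{KV}. These methods need only membership queries, but the bound obtained with separation queries is quadratic too \cite{DL}. For densities proportional to $e^{-f(x)-|x|^2/2}$ with a $G$-Lipschitz $f$, work on Langevin and proximal methods \cite{DMM,LC,GLL,FYC} has led to the bound $\Ot(G^2)$. To our knowledge, it has remained open whether first-order information can beat these quadratic bounds. Optimization suggests that it cannot: for $d\ge G^2$, minimizing $f(x)+|x|^2/2$ to a small constant accuracy takes order $G^2$ queries \cite{NY}.

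We prove that it can. From a cold start, the restricted Gaussian costs $\Ot(d)$ queries, the Lipschitz potential $\Ot(G+\sqrt d)$, and the isotropic body $\Ot(d^{5/4})$. All three bounds follow from Theorem~\ref{t:main}.

Our use of momentum is partly motivated by Ruszczy\'nski's study of the subgradient method with averaging \cite{Rus}. There, subgradients never move the point itself; they only update a direction vector. The path of the point is therefore regular enough for a chain formula that holds for any selection of subgradients. The formula is applied to a Lyapunov function, the objective plus a term for the direction, and the constraint contributes only inequalities of a favorable sign. Our Lyapunov function has a similar form, for laws instead of points. The objective corresponds to the relative entropy of the position, and the direction term to the conditional relative entropy of the velocity.

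Several other ingredients are known. Reflections under the graph of a density appear in \cite{Neal}, and inside a convex body in \cite{GP}. Random reflection times are used in \cite{BVD}, and redrawing the velocity along the gradient in \cite{MDS}. Cao, Lu, and Wang \cite{CLW} proved that kinetic dynamics accelerate convergence in $L^2$. Eberle and L\"orler \cite{EL} extended this to convex domains with specular reflection; theirs is the closest earlier result for constraints. It concerns an idealized process, and an $L^2$ estimate is efficient only from a warm start. Our main observation is that the normal velocity can be redrawn at \emph{every} reflection without slowing convergence, and that this bounds the number of reflections even far from equilibrium.

Our main tool is a transport formula on a path. The idea of differentiating the Wasserstein distance along kinetic dynamics, in order to obtain decay of entropy, is due to Lu \cite{Lu} and Mitra \emph{et al.}\ \cite{MSWW}, for smooth potentials in continuous time. We prove a discrete version that needs no regularity.

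We end with an example that gives matching lower bounds for the first two cases.

\section{The transport formula on a path}

We write $h$ for the differential entropy, $I$ for the mutual information, and $\Wc_2$ for the quadratic Wasserstein distance between laws, or between the laws of random vectors. For a law $P$ and a finite measure $Q$ we set $D(P\|Q)=\int\log(dP/dQ)\,dP$. The standard facts that we use are stated in the Appendix.

A coupling with little mutual information cannot be close to optimal. The following form of this fact is known from the theory of the Schr\"odinger problem \cite{CGP,GLR}. We give a short proof by the integral maximum principle \cite{Gri}.

\begin{lemma}\label{l:gap}
If random vectors $X,Y\in\Rb^n$ have finite second moments and finite entropies, then for every $t>0$,
\[
\tfrac12\Wc_2^2(X,Y)\le\tfrac12\Eb|X-Y|^2+t\Big[I(X;Y)-\tfrac12h(X)-\tfrac12h(Y)+\tfrac n2\log(2\pi t)\Big].
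\]
\end{lemma}

\begin{proof}
Let $p_X,p_Y$ be the densities. Take a bounded Lipschitz function $\varphi_0$ and its Hopf--Lax evolution $\varphi_\theta$ (Theorem~\ref{a:HL}). Let $u_\theta$ solve $\partial_\theta u=\frac t2\Delta u$ with $u_0=e^{-\varphi_0/t}\sqrt{p_X}$. The function $\theta\mapsto\int u_\theta^2e^{2\varphi_\theta/t}$ is continuous on $[0,1]$, locally Lipschitz on $(0,1]$, and equal to 1 at 0. Integration by parts shows that its derivative is, almost everywhere,
\[
\int e^{2\varphi/t}\Big(t\,u\Delta u-\frac1t u^2|\nabla\varphi|^2\Big)=-\frac1t\int e^{2\varphi/t}\,|t\nabla u+u\nabla\varphi|^2\le0 .
\]
Thus $\int u_1^2e^{2\varphi_1/t}\le1$, and $\int\sqrt{p_Y}\,u_1e^{\varphi_1/t}\le1$ by the Cauchy--Schwarz inequality. When $u_1$ is expressed by the heat kernel, this reads $\iint e^{\chi(x,y)}p_X(x)p_Y(y)\,dx\,dy\le1$, where
\[
\chi(x,y)=\frac{\varphi_1(y)-\varphi_0(x)-\frac12|x-y|^2}{t}-\tfrac12\log\big(p_X(x)p_Y(y)\big)-\tfrac n2\log(2\pi t).
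\]
By Theorem~\ref{a:ent}(ii), $\Eb\chi(X,Y)\le I(X;Y)$. It remains to take the supremum over $\varphi_0$ and use Kantorovich duality.
\end{proof}

Consider now a random path $Z_{k+1}=Z_k+\tau U_k$ in $\Rb^n$, with $\tau>0$, and a law $\nu$. Suppose that $\nu$, the vectors $Z_k$, and the pairs $(Z_k,U_k)$ have finite second moments and finite entropies. Put
\[
\omega_k=\tfrac12\Wc_2^2(Z_k,\nu),\qquad h_k=h(Z_k),\qquad
A_k=\tfrac12\Eb|U_k|^2-h(Z_k,U_k)+\tfrac n2\log(2\pi).
\]
Let $Y_k\sim\nu$ be optimally coupled with $Z_k$, and conditionally independent of the path given $Z_k$. We write $\Delta^2a_k=a_{k+1}-2a_k+a_{k-1}$.

\begin{theorem}\label{t:path}
For every $k\ge1$,
\begin{multline*}
\Delta^2\omega_k\le\tau\,\Eb\langle Z_k-Y_k,\,U_k-U_{k-1}\rangle\\
+\tau^2\Big[A_k+A_{k-1}+2h_k+\tfrac12(h_{k+1}+h_{k-1})-h(\nu)\Big].
\end{multline*}
\end{theorem}

\begin{proof}
By data processing and a linear change of variables,
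\[
I(Z_{k+1};Y_k)\le I(Z_{k+1};Z_k)=h_k+h_{k+1}-h(Z_k,U_k)-n\log\tau .
\]
We apply Lemma~\ref{l:gap} to the pair $(Z_{k+1},Y_k)$ with $t=\tau^2$. After expanding $|Z_k-Y_k+\tau U_k|^2$ we get
\[
\omega_{k+1}\le\omega_k+\tau\Eb\langle Z_k-Y_k,U_k\rangle+\tau^2\big[A_k+h_k+\tfrac12h_{k+1}-\tfrac12h(\nu)\big].
\]
The same argument for the pair $(Z_{k-1},Y_k)$ gives
\[
\omega_{k-1}\le\omega_k-\tau\Eb\langle Z_k-Y_k,U_{k-1}\rangle+\tau^2\big[A_{k-1}+h_k+\tfrac12h_{k-1}-\tfrac12h(\nu)\big].
\]
The assertion is the sum of these two inequalities.
\end{proof}

Second differences will be summed by the identity
\begin{equation}\label{sum}
a_N=a_0+N(a_1-a_0)+\sum_{k=1}^{N-1}(N-k)\,\Delta^2a_k .
\end{equation}

\section{The method with random reflections}

Suppose $K$ is compact and contains the unit ball $B$, and $f$ is $m$-Lipschitz on $K$. We work with points $z=(x,y)\in\Rb^n$, $n=d+1$, and denote the last coordinate vector by $e$. Define
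\[
\ell(x)=\frac{f(x)-f(0)}m-2,\qquad \Omega=\{(x,y):x\in K,\ y\ge\ell(x)\},
\]
and let $\nu$ be the law with density $\Zc^{-1}e^{-my}\mathbf 1_\Omega(z)$. Its $x$-marginal is $\mu$. The set $\Omega$ is closed and convex, and it contains the unit ball of $\Rb^n$. One separation query to $\Omega$ costs at most two queries to the given oracles.

Let $q(z)=\inf\{\lambda>0:z/\lambda\in\Omega\}$. For a small $\delta>0$ we use the penalty
\[
\Psi(z)=\big(q(z)-1\big)_+/\delta .
\]
It is convex and $1/\delta$-Lipschitz. It is nonincreasing in $y$, because $q(e)=0$.

Fix $\eta>0$ and suppose $\Psi(z)>\eta$. Bisection on $[0,|z|]$ finds $\lambda\ge q(z)-\delta\eta$ with $z/\lambda\notin\Omega$. We scale the vector $c$ returned by the oracle at $z/\lambda$ so that $\langle c,z/\lambda\rangle=1$. Then $\langle c,\cdot\rangle\le1$ on $\Omega$, and hence $\langle c,\cdot\rangle\le q(\cdot)$. The vector $g(z)=c/\delta$ depends on $z$ alone and satisfies
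\begin{equation}\label{subgrad}
0<|g(z)|\le1/\delta,\qquad \Psi(z')\ge\Psi(z)+\langle g(z),z'-z\rangle-\eta\quad\text{for all }z'.
\end{equation}
For its direction $\hat g(z)=g(z)/|g(z)|$ it follows that
\begin{equation}\label{sign}
\langle\hat g(z),z-z'\rangle\ge0\quad\text{for all }z'\in\Omega .
\end{equation}

The method starts from a uniform point of $B$ and performs $L$ epochs. An epoch transforms $X\in K$ into $X^+\in K$ as follows. Each occurrence of $\xi$ stands for a new standard exponential variable, and $\gamma$ is the standard Gaussian law in $\Rb^n$. We set $Z_0=(X,\ell(X)+\xi/m)$, draw $V_0\sim\gamma$, and compute for $k=0,\dots,N-1$
\begin{equation}\label{move}
U_k=V_k-\tau me,\qquad Z_{k+1}=Z_k+\tau U_k .
\end{equation}
With probability $1-\exp\big(-(\Psi(Z_{k+1})-\Psi(Z_k)-\eta)_+\big)$, a \emph{reflection} occurs at $Z_{k+1}$:
\begin{equation}\label{reflect}
V_{k+1}=U_k-\iota_{k+1}\,\hat g(Z_{k+1}),\qquad \iota_{k+1}=\langle\hat g(Z_{k+1}),U_k\rangle+\sqrt{2\xi}.
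\end{equation}
Otherwise $V_{k+1}=U_k$ and $\iota_{k+1}=0$. At a reflection we have $\Psi(Z_{k+1})>\eta$, so \eqref{subgrad} applies there and gives $\langle g(Z_{k+1}),U_k\rangle>0$. Thus $\iota_{k+1}\ge\sqrt{2\xi}$.

Finally, we draw an independent index $J\in\{1,\dots,N-1\}$ with $\Pb(J=k)$ proportional to $N-k$, and apply to $Z_J$ the random map
\begin{equation}\label{shrink}
z\mapsto z/\lambda\in\Omega,\qquad\lambda=\max\{1,q(z)\}+\tfrac32\delta\xi .
\end{equation}
The $x$-component of the result is $X^+$.

The number $N$ will be very large, but the steps between reflections can be skipped. A \emph{flight} that starts from $(z,v)$ visits the points $z_j=z+j\tau v-\frac12j(j+1)\tau^2me$. Since $\Psi$ is convex and nonincreasing in $y$, the sequence $\phi_j=\Psi(z_j)-j\eta$ is convex. The probability of no reflection at $z_1,\dots,z_j$ is $e^{-\Lambda_j}$, where
\begin{equation}\label{chain}
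\Lambda_j=\sum_{i<j}(\phi_{i+1}-\phi_i)_+=\phi_j-\min_{i\le j}\phi_i .
\end{equation}
This discrete chain formula reduces a flight to two bisections: one for the minimum of $\phi$, and one for the first $j$ with $\Lambda_j>\xi$.

\section{Convergence analysis}

We assume that numbers $R$, $m$, and $\sigma$ are known for which the following holds:
\begin{description}
\item[(A1)] $B\subset K\subset RB$;
\item[(A2)] $m\ge d$, the function $f$ is $m$-Lipschitz on $K$, and $f(0)-\min_Kf\le m$;
\item[(A3)] $\sigma\ge R/\sqrt m$, and $\Wc_2^2(P,\mu)\le2\sigma^2D(P\|\mu)$ for every law $P$.
\end{description}
The radius 1 in (A1) is a choice of scale. Condition (A3) is Talagrand's inequality; Corollary~\ref{c:main} verifies it in the cases of interest.

The letter $C$ denotes absolute constants. For a sufficiently large absolute constant $\Theta_0$ we put $\Theta=\lceil\max\{m,R,\sigma,1/\varepsilon,\Theta_0\}\rceil$ and
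\begin{equation}\label{param}
\delta=\Theta^{-4},\quad N=\Theta^{15},\quad\tau=6\sigma/N,\quad\eta=N^{-2},\quad L=\lceil20\log\Theta\rceil .
\end{equation}
By (A2), $y\ge-3$ on $\Omega$, and so $-y\le3q(z)$ for all $z$. We use two finite measures,
\[
\Pi=\Zc^{-1}e^{-my-\Psi(z)}\,dz\,\gamma(dv),\qquad\nu'=\Zc^{-1}e^{-my-\frac23\Psi(z)}\,dz .
\]

\begin{lemma}\label{l:shrink}
The map \eqref{shrink} sends $\nu'$ to a measure bounded by $(1-8m\delta)^{-1}\nu$. In particular, $\nu'$ and $\Pi$ have mass at most 2.
\end{lemma}

\begin{proof}
Let $\theta=2/(3\delta)$. Under $\nu'$, the pair $(z,\lambda)$ has the density $\Zc^{-1}e^{-my}\,\theta e^{-\theta(\lambda-1)}$ on the set $\{\lambda\ge1,\ q(z)\le\lambda\}$. Hence the density of $z/\lambda$ at a point $(x,y)\in\Omega$ is
\[
\Zc^{-1}\int_1^\infty\lambda^ne^{-\lambda my}\,\theta e^{-\theta(\lambda-1)}\,d\lambda .
\]
Since $n\le2m$ and $y\ge-3$, we have $\lambda^ne^{-\lambda my}\le e^{-my}e^{5m(\lambda-1)}$. The integral is thus at most $e^{-my}(1-5m/\theta)^{-1}$.
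\end{proof}

Our Lyapunov function is $W_k=D\big(\mathrm{law}(Z_k,V_k)\,\|\,\Pi\big)$. The next lemma shows that it hardly increases, whichever vectors satisfying \eqref{subgrad} the oracle supplies.

\begin{lemma}\label{l:lyap}
Suppose $\kappa=D(\mathrm{law}(X)\|\mu)\le\Theta^2$. Then for $0\le k\le N$,
\[
W_k\le\kappa+C\Theta^{-3},\qquad\Eb|V_k|^2+\Eb\Psi(Z_k)\le C(m+\kappa).
\]
\end{lemma}

\begin{proof}
All second moments are finite, by \eqref{move}--\eqref{reflect}. We have $W_0=\kappa$, because $\Pi=\nu\otimes\gamma$ on $\Omega\times\Rb^n$.

The map $(z,v)\mapsto(z',u)$ in \eqref{move} preserves the Lebesgue measure, and
\begin{equation}\label{energy}
my+\tfrac12|v|^2=my'+\tfrac12|u|^2+\tfrac12\tau^2m^2 .
\end{equation}
It therefore sends $\Pi$ to a measure bounded by $e^{\eta+b}\,\Pi$, where
\[
b=b(z',u)=\Psi(z')-\Psi(z'-\tau u)-\eta .
\]
We fix $z'$ and follow the measure $e^b\gamma$ through the reflection rule, which keeps $u$ with probability $e^{-b_+}$. If $\Psi(z')\le\eta$, then $b\le0$, nothing is reflected, and $e^b\gamma\le\gamma$.

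Otherwise, put $a=\tau|g(z')|\le\tau/\delta\le1$ and $w=\langle\hat g(z'),u\rangle$. By \eqref{subgrad}, $b\le aw$. The part that is kept has density $\min(1,e^b)\le\min(1,e^{aw})$ with respect to $\gamma$. For each value of the component of $u$ orthogonal to $\hat g(z')$, the reflected mass is at most
\[
\int(e^{aw}-1)_+\,\frac{e^{-w^2/2}}{\sqrt{2\pi}}\,dw\le\frac{a+Ca^2}{\sqrt{2\pi}} .
\]
This mass is redistributed over $w<0$ with the density $|w|e^{-w^2/2}$. The resulting density with respect to $\gamma$ is at most 1 for $w\ge0$, and for $w<0$ it is at most
\[
e^{-a|w|}+(a+Ca^2)|w|\le1+Ca^2(1+w^2).
\]
Theorem~\ref{a:ent}(i) now yields
\begin{equation}\label{onestep}
W_{k+1}\le W_k+\eta+C(\tau/\delta)^2\big(1+\Eb|V_{k+1}|^2\big).
\end{equation}
In particular, all $W_k$ are finite. By Theorem~\ref{a:ent}(ii) and Lemma~\ref{l:shrink},
\begin{equation}\label{moments}
\tfrac14\Eb|V_k|^2+\tfrac13\Eb\Psi(Z_k)\le W_k+\log\big(2^{n/2}\nu'(\Rb^n)\big)\le W_k+m+1 .
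\end{equation}
The numbers $a_k=W_k+m+2\ge1$ thus satisfy $(1-C\tau^2/\delta^2)\,a_{k+1}\le a_k+\eta$. Here $a_0\le2\Theta^2$, $N\tau^2/\delta^2\le36\Theta^{-5}$, and $N\eta=\Theta^{-15}$. Hence $a_k\le a_0+C\Theta^{-3}$. This is the first assertion, and \eqref{moments} gives the second.
\end{proof}

\begin{theorem}\label{t:main}
Under {\rm(A1)--(A3)}, the method with the parameters \eqref{param} can be implemented with an expected number of $O(\sigma m\log^3\Theta)$ queries, so that the law of its output is within total variation distance $\varepsilon$ of $\mu$.
\end{theorem}

\begin{proof}
In the first two steps we study one epoch with $\kappa=D(\mathrm{law}(X)\|\mu)\le\Theta^2$. Let $y_k$ and $y_\nu$ be the means of the last coordinate of $Z_k$ and of $\nu$, and let $\psi_k=\Eb\Psi(Z_k)$. For $1\le k\le N-1$,
\begin{equation}\label{accel}
U_k-U_{k-1}=-\iota_k\,\hat g(Z_k)-\tau me,\qquad\iota_k\ge0,
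\end{equation}
where the first term is absent if there is no reflection.

\emph{Step 1: Decrease of the Entropy.} Put $H_k=D(\mathrm{law}(Z_k)\|\nu')$. Then $-1\le H_k\le W_k$, by Lemma~\ref{l:shrink} and data processing. The entropies in Theorem~\ref{t:path} are therefore finite. The definitions and \eqref{energy} give
\begin{gather*}
h_k=my_k+\tfrac23\psi_k-H_k+\log\Zc,\qquad h(\nu)=my_\nu+\log\Zc,\\
A_k\le W_k-my_{k+1}-\psi_k-\log\Zc .
\end{gather*}
Since $Y_k\in\Omega$, inequality \eqref{sign} shows that the reflections in \eqref{accel} have a favorable sign, whatever their size:
\[
\Eb\langle Z_k-Y_k,U_k-U_{k-1}\rangle\le-\tau m(y_k-y_\nu).
\]
We substitute these relations into Theorem~\ref{t:path} and obtain
\begin{equation}\label{virial}
\Delta^2\omega_k\le\tau^2\big[W_k+W_{k-1}-3H_k+\beta_k-\beta_{k-1}\big],
\end{equation}
with
\[
\beta_k=\tfrac12(H_k-H_{k+1})-\tfrac m2(y_k+y_{k+1})+\tfrac13(\psi_{k+1}+2\psi_k).
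\]
By Lemma~\ref{l:lyap}, $|y_k|\le R+3+6\sigma\max_j\Eb|U_j|\le C\Theta^2$, and so $|\beta_k|\le C\Theta^3$. Consequently,
\[
\sum_{k=1}^{N-1}(N-k)(\beta_k-\beta_{k-1})=\sum_{k=1}^{N-1}(\beta_k-\beta_0)\le CN\Theta^3 .
\]

Next we bound the initial terms. Couple $X$ optimally with a point of law $\mu$, and lift both to $\Omega$ with the same $\xi$. As $\ell$ is 1-Lipschitz, (A3) gives $\omega_0\le2\sigma^2\kappa$. As $V_0$ is centered and independent of $(Z_0,Y_0)$,
\[
\omega_1-\omega_0\le-\tau^2m(y_0-y_\nu)+\tfrac12\tau^2(n+\tau^2m^2)\le C\tau^2\Theta^2 .
\]
Let $\bar H=\sum_k\Pb(J=k)H_k$. From \eqref{sum}, \eqref{virial}, and Lemma~\ref{l:lyap},
\[
0\le\omega_N\le2\sigma^2\kappa+\tau^2\binom N2\big(2\kappa+C\Theta^{-3}-3\bar H\big)+CN\tau^2\Theta^3 .
\]
Since $\tau^2\binom N2\ge9\sigma^2$, we get $\bar H\le\frac{20}{27}\kappa+C\Theta^{-3}$. By convexity, $D(\mathrm{law}(Z_J)\|\nu')\le\bar H$. Lemma~\ref{l:shrink} and Theorem~\ref{a:ent}(i) then give
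\begin{equation}\label{contract}
D(\mathrm{law}(X^+)\|\mu)\le\tfrac34\kappa+C\Theta^{-3}.
\end{equation}

\emph{Step 2: The Number of Reflections.} For $M_k=\frac12\Eb|Z_k|^2$ we have
\[
\Delta^2M_k=\tau\Eb\langle Z_k,U_k-U_{k-1}\rangle+\tfrac12\tau^2\big(\Eb|U_k|^2+\Eb|U_{k-1}|^2\big).
\]
At a reflection, \eqref{sign} with $z'=\hat g(Z_k)\in\Omega$ gives $\langle\hat g(Z_k),Z_k\rangle\ge1$. Also $-y_k\le3(1+\delta\psi_k)\le C$. By \eqref{accel} and Lemma~\ref{l:lyap},
\[
\Delta^2M_k\le-\tau\,\Eb\iota_k+C\tau^2(m+\kappa).
\]
Moreover, $M_0\le CR^2$, $M_1-M_0\le C\tau^2m$, and $M_N\ge0$. Identity \eqref{sum} yields
\[
\tau\sum_{k=1}^{N-1}(N-k)\,\Eb\iota_k\le CR^2+C\sigma^2(m+\kappa).
\]
Now $\iota_k\ge\sqrt{2\xi}$ at a reflection, with a new variable $\xi$, and $\Eb\sqrt{2\xi}>1$. Hence $\Eb\iota_k$ is at least the probability of a reflection at $Z_k$. We also have $\Pb(J>k)\le(N-k)/(N-1)$ and $R^2\le\sigma^2m$. The expected number of reflections before time $J$ is thus at most
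\begin{equation}\label{count}
C\sigma(m+\kappa).
\end{equation}

\emph{Step 3: Iteration.} Let $\kappa_j$ be the relative entropy with respect to $\mu$ after $j$ epochs. For the uniform law on $B$,
\[
\kappa_0\le d\log R+\max_Bf-\min_Kf\le m(2+\log R)\le\Theta^2 .
\]
By \eqref{contract} and induction, $\kappa_j\le\Theta^2$ and $\kappa_j\le(3/4)^j\kappa_0+C\Theta^{-3}$. Thus $\kappa_L\le\varepsilon^2/2$, and Pinsker's inequality bounds the total variation error by $\varepsilon/2$. By \eqref{count} and $\sigma m\ge1$, the expected number of flights in all epochs is $O(\sigma m\log\Theta)$.

\emph{Step 4: Implementation.} We stop and return the origin if $|Z_0|$, or the speed at the start of a flight, exceeds $N^2$. By Lemma~\ref{l:lyap} and Markov's inequality, this has probability $O(N^{-2})$ per epoch. Otherwise all the points involved have norm at most $N^3$. Each vector $g(z)$, and each value of $\Psi$ to the accuracy $\eta'=N^{-5}$, then costs $O(\log\Theta)$ queries.

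In a flight, we bisect on the sign of the computed differences $\phi_{i+1}-\phi_i$. This finds an index $i^*$ with a nonpositive computed difference on its left and a nonnegative one on its right, where these exist. By convexity, all true differences before $i^*$ are at most $2\eta'$, and all later ones are at least $-2\eta'$. By \eqref{chain}, every $\Lambda_j$ can now be evaluated with an error of at most $4N\eta'$: we use 0 for $j\le i^*$, and the computed $\phi_j-\phi_{i^*}$ for $j>i^*$.

A second bisection finds the first $j$ with $\Lambda_j>\xi$, or shows that time $J$ comes first. We stop and return the origin if $\xi$ is within $4N\eta'$ of a computed value; otherwise every comparison is correct. This stop has probability at most $16N^2\eta'$ per flight, and so $O(N^{-2})$ per epoch. Each flight costs $O(\log^2\Theta)$ queries.

In \eqref{shrink} we use an upper estimate of $q(z)$ with an error of at most $\delta\eta'$. This changes the law of $\lambda$ by at most $\eta'$ in total variation.

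The implemented and the exact method can therefore be coupled so that they agree outside an event of probability $O(LN^{-2})\le\varepsilon/2$. There are never more than $LN$ flights, so this event adds $O(1)$ to the expected cost. Step 3 completes the proof.
\end{proof}

The bounds announced in the Introduction follow by truncation and scaling.

\begin{corollary}\label{c:main}
The following laws can be sampled to total variation distance $\varepsilon$, with no warm start:
\begin{description}
\item[(i)] the standard Gaussian restricted to a closed convex set $K\supset B$, with $\Ot(d)$ queries;
\item[(ii)] the law with density proportional to $e^{-f(x)-|x|^2/2}$ on $\Rb^d$, where $f$ is convex and $G$-Lipschitz, with $\Ot(G+\sqrt d)$ queries;
\item[(iii)] the uniform law on a convex body with $B\subset K\subset RB$, with $\Ot(dR)$ queries, and the uniform law on an isotropic convex body, with $\Ot(d^{5/4})$ queries.
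\end{description}
\end{corollary}

\begin{proof}
We apply Theorem~\ref{t:main} with the accuracy $\varepsilon/2$, after restricting the law, where needed, to a ball that holds all but $\varepsilon/2$ of its mass. Put $r_0=\sqrt d+\sqrt{2\log(2/\varepsilon)}$.

(i) The mode is 0. By Theorem~\ref{a:tal}(i), we may restrict to $r_0B$ and take $R=r_0$, $m=r_0^2$, and $\sigma=1$.

(ii) The mode has norm at most $G$, so we may restrict to $rB$ with $r=G+r_0$. We rescale this ball to $B$. The potential $f(rx)+r^2|x|^2/2$ is $2r^2$-Lipschitz on $B$ and $r^2$-strongly convex. Its value at 0 exceeds its minimum by at most $G^2/2$. Thus $R=1$, $m=2r^2$, and $\sigma=1/r$ are admissible, and $\sigma m=2r$.

(iii) We take $f=0$ and $m=d$. By Theorem~\ref{a:tal}(ii), $\sigma=2R$ is admissible. If $K$ is isotropic, Theorem~\ref{a:iso} shows that $B\subset K$, and lets us restrict to $K\cap RB$ with $R=\sqrt d\,\log(2e/\varepsilon)$. The restricted law has a density at most twice the original one. Its one-dimensional marginals therefore have variances at most 2, and densities at most 2, hence variances at least $1/48$. An affine map of bounded distortion makes it isotropic, and Theorem~\ref{a:iso} gives (A3) with $\sigma=C\sqrt R+R/\sqrt d$.
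\end{proof}

\section{Example}

We hide $k$ directions in $\Rb^d$, in the manner of \cite{NY}. Let $u_1,\dots,u_k$ be a uniformly random orthonormal system, and put
\[
M(x)=\max_j\langle u_j,x\rangle,\qquad K=\{x:M(x)\le1\},\qquad f(x)=k\,\big(M(x)-1\big)_+ .
\]
Then $B\subset K$, and $f$ is convex and $k$-Lipschitz. Both oracles can be realized by the following answer at $x$: the index 0 if $M(x)\le1$, and otherwise the least maximizing index $j$ together with $u_j$.

\begin{theorem}\label{t:lower}
There are absolute constants $c>0$ and $k_0$ with the following property. Let $d\ge k\ge k_0$. A randomized algorithm that samples to total variation distance $1/2$, in case {\rm(i)} of Corollary~\ref{c:main} or in case {\rm(ii)} with $G=k$, needs at least $ck/\log k$ queries in expectation on some instance.
\end{theorem}

\begin{proof}
Let $s=\lfloor c'k/\log k\rfloor$ for a small constant $c'>0$. Let $E$ be the set of points $x$ such that $|x|^2\le20d$ and
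\[
\sum_{j\notin S}\langle u_j,x\rangle\le-k/40\quad\text{for all }S\subset\{1,\dots,k\}\text{ with }|S|\le s .
\]
We first show that $\mu(E)\ge0.85$. Denote by $\mu_t$ the standard Gaussian conditioned on $M\le t$, and by $\Phi$ the standard normal distribution function. In case (i), $\mu=\mu_1$. In case (ii), $\mu$ is a mixture of the laws $\mu_t$, $t\ge1$, with weights proportional to $e^{-kt}\Phi(t)^k$. Since $1/\Phi(1)<e^{0.2}$, the values $t>2$ have total weight at most $e^{-0.8k}$.

For $t\in[1,2]$, the coordinates $\langle u_j,x\rangle$ are independent under $\mu_t$, with means below $-0.055$ and second moments at most 1. By the inequalities of Chebyshev and Markov, with probability at least $0.9-C/k$ we have
\[
\sum_j\langle u_j,x\rangle\le-k/20,\qquad\sum_j\langle u_j,x\rangle^2\le20k,\qquad|x|^2\le20d .
\]
Removing $s$ terms changes the first sum by at most $\sqrt{20ks}\le k/40$. This proves the claim for large $k$.

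Now fix the random seed of an algorithm that makes at most $s$ queries. For a sequence $\mathbf j\in\{0,\dots,k\}^s$, let $S$ be the set of its nonzero entries, and let $x_{\mathbf j}$ be the output when the answers have the indices $\mathbf j$. This point is a function of $(u_j)_{j\in S}$. Given these vectors, $\sum_{j\notin S}u_j$ is uniform on a sphere of radius at most $\sqrt k$, in a subspace of dimension at least $d/2$. A cap $\{\theta:\theta_1\ge t\}$ of the unit sphere in $\Rb^p$ has measure at most $e^{-pt^2/2}$. Hence $\Pb(x_{\mathbf j}\in E)\le e^{-k/128000}$. The actual output is one of the $(k+1)^s$ points $x_{\mathbf j}$. If $c'$ is small, it belongs to $E$ with probability at most $0.1$.

An algorithm whose expected cost is at most $s/10$ on every instance exceeds $s$ queries with probability at most $0.1$. Its output thus lies in $E$ with probability at most $0.2$, on average over the instances. The assumed accuracy requires at least $0.85-0.5$, a contradiction.
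\end{proof}

We take $k=d$ in case (i) and $k=\lfloor G\rfloor$ in case (ii). Up to logarithmic factors, the query complexity is therefore $d$ for the restricted Gaussian, and $G$ for Lipschitz potentials with $G\le d\le G^2$. Outside this range we do not determine the complexity of case (ii); for $d\gg G^4$ the earlier bound $\Ot(G^2)$ is the better one. We do not claim that the bounds in case (iii) are optimal.

\begin{appendices}
\section{Entropy and transport inequalities}

The first theorem consists of the data processing inequality and the Gibbs variational principle.

\begin{theorem}\label{a:ent}
Let $P$ be a law, and let $Q$ and $Q'$ be finite measures.
\begin{description}
\item[(i)] If a Markov kernel sends $P$ to $P'$, and $Q$ to a measure bounded by $e^\chi Q'$ with $\chi\ge0$, then $D(P'\|Q')\le D(P\|Q)+\int\chi\,dP'$.
\item[(ii)] For every $P$-integrable $\chi$, we have $\int\chi\,dP\le D(P\|Q)+\log\int e^\chi\,dQ$.
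\end{description}
\end{theorem}

\begin{theorem}[see \cite{BGL}]\label{a:HL}
For a bounded Lipschitz $\varphi_0$, the function $\varphi_\theta(y)=\inf_x\{\varphi_0(x)+|x-y|^2/(2\theta)\}$ is bounded and Lipschitz in $(\theta,y)$, and $\partial_\theta\varphi+\frac12|\nabla\varphi|^2=0$ almost everywhere. Moreover, $\frac12\Wc_2^2(X,Y)=\sup_{\varphi_0}\Eb[\varphi_1(Y)-\varphi_0(X)]$.
\end{theorem}

Talagrand's inequality follows from the logarithmic Sobolev inequality \cite{OV,BGL}. The criteria of Bakry--\'Emery and Holley--Stroock \cite{BGLbook} give the inequalities below. The tail bound is Gaussian concentration, combined with $\Eb|X-x^*|^2\le d/\alpha$.

\begin{theorem}\label{a:tal}
Let $\mu$ be given by \eqref{target}.
\begin{description}
\item[(i)] If $f$ is $\alpha$-strongly convex on $K$, with the minimizer $x^*$, then $\Wc_2^2(P,\mu)\le\frac2\alpha D(P\|\mu)$ for all $P$, and $\mu\{\sqrt\alpha\,|x-x^*|>\sqrt d+t\}\le e^{-t^2/2}$ for $t\ge0$.
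\item[(ii)] If $f=0$ and $K\subset RB$, then $\Wc_2^2(P,\mu)\le2\sqrt e\,R^2D(P\|\mu)$ for all $P$.
\end{description}
\end{theorem}

A law is isotropic if it has mean 0 and identity covariance.

\begin{theorem}\label{a:iso}
Let $\mu$ be the uniform law on a convex body $K$, and suppose $\mu$ is isotropic. Then $B\subset K$ \cite{KLS95}. The one-dimensional marginals of $\mu$ have densities at most 1, and $\mu\{|x|>t\sqrt d\}\le e^{1-t}$ for $t>1$ \cite{LV}. Finally, $\mu$ satisfies the logarithmic Sobolev inequality with a constant $O(\operatorname{diam}K)$ \cite{LeeV}, and so $\Wc_2^2(P,\mu)\le C\operatorname{diam}(K)\,D(P\|\mu)$ for all $P$.
\end{theorem}
\end{appendices}

\end{document}
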